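# Bipartite links and Erdős's jumping problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős asked whether $r!/r^r$ is a jump for $r$-uniform hypergraphs. We prove that it is not a jump for any $r\ge4$. For all sufficiently large $r$ we solve the jumping problem completely: the set of Turán densities of $r$-graphs is $\{0\}\cup[r!/r^r,1]$. We also show that $3/8$ is a non-jump for 3-graphs, which disproves a conjecture of Liu and Mubayi.

## 1. Introduction

Let $\Pi_r$ be the set of Turán densities of families of $r$-graphs, where the family may be empty or infinite. Put $\rho_r=r!/r^r$. A number $\alpha\in[0,1)$ is a *jump* for $r$-graphs if $\Pi_r\cap(\alpha,\alpha+\varepsilon)=\emptyset$ for some $\varepsilon>0$. Otherwise it is a *non-jump*.

Erdős [2] proved that $\Pi_r\cap(0,\rho_r)=\emptyset$. He conjectured that every number is a jump, which Frankl and Rödl [4] disproved. He also offered 500 dollars for deciding whether $\rho_r$ itself is a jump.

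**Previous results.**

- Frankl, Peng, Rödl and Talbot [3] showed that $\frac52\rho_r$ is a non-jump for $r\ge3$. Shaw [10] obtained $2\rho_r$ for $r\ge4$. Very recently, $\rho_r$ was shown to be a non-jump for $r\ge5$; see the note [13]. That note, which I have seen only in excerpts, also contains further non-jump results. None of them is used here.
- For 3-graphs, the smallest known non-jump fell from $5/9$ [3] to $12/25$ [11], to $0.4552\ldots$ [10], and then to $4/9$, by Liu and Mubayi [6]. They conjectured that every number in $[0,4/9)$ is a jump. Baber and Talbot [1] proved that $[0.2299,0.2316)$ and $[0.2871,8/27)$ consist of jumps.
- Liu and Pikhurko [7] proved that for each $r\ge3$ there is $\delta_r>0$ with $[1-\delta_r,1]\subseteq\Pi_r$.

**New results.**

**Theorem 1.** *The number $\rho_4=3/32$ is a non-jump for 4-graphs. Consequently $\rho_r$ is a non-jump for every $r\ge4$.*

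**Theorem 2.** *There is $\delta>0$ such that $[\rho_r,(1+\delta)\rho_r]\subseteq\Pi_r$ for all $r\ge13$. For all sufficiently large $r$,*
$$\Pi_r=\{0\}\cup[\rho_r,1],$$
*so the jumps are exactly the numbers in $[0,\rho_r)$.*

**Theorem 3.** *The number $3/8$ is a non-jump for 3-graphs.*

To my knowledge, Theorem 2 is the first determination of $\Pi_r$ for any $r\ge3$. The remaining case of Erdős's question, whether $2/9$ is a jump for 3-graphs, is not settled here.

**The idea.** The starting point is Yang's counterexample [12] to the Erdős–Sós bipartite-link conjecture. His template is an unequally weighted perturbation of a complete tripartite 3-graph. Every link is bipartite, but the bipartitions differ from link to link and may cut across the natural parts. With suitable weights, this freedom yields a tiny gain.

We also give each link its own bipartition. The loss in density is then a sum of squares, which vanishes when all the bipartitions are balanced. In that case one extra edge gives a gain. We arrange that the bipartitions can be balanced only by using a long chain of light vertices, so no small subgraph sees the gain.

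## 2. Preliminaries

A *weighting* assigns nonnegative reals to the vertices. We use the same letter for a vertex and its weight, and write $|X|$ for the total **weight** of a set $X$. For an $r$-graph $G$, let $P_G$ be the sum, over all edges, of the product of the weights in the edge. The *Lagrangian* $\lambda(G)$ is the maximum of $r!\,P_G$ over weightings of total weight 1.

We use the following theorem of Pikhurko [9] (see also [7, Section 2.1]): *for $r\ge3$, the set $\Pi_r$ is the closure of the set of Lagrangians of finite $r$-graphs.*

Put $\kappa(G)=\lambda(G)/\rho_r$. This is the maximum of $P_G$ at total weight $r$. Suppose $P_G$ is homogeneous of degree $r_i$ in the $i$th block of a vertex partition. Then weighted AM–GM shows that this maximum is attained with block weights $r_i$.

In particular, for vertex-disjoint $G$ and $H$, the hypergraph with polynomial $P_GP_H$ has $\kappa=\kappa(G)\kappa(H)$. Writing $K_r=\Pi_r/\rho_r$, we obtain the known relations (compare [5, 8])
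$$K_rK_s\subseteq K_{r+s},\qquad K_r\subseteq K_{r+1}.\tag{1}$$

The next lemma is the standard criterion from [4].

**Lemma 4.** *Suppose that for every $m$ there is an $r$-graph $G$ with $\lambda(G)>\alpha$ in which every subgraph on at most $m$ vertices has Lagrangian at most $\alpha$. Then $\alpha$ is a non-jump.*

*Proof.* Sample $m\ge r$ vertices independently from an optimal weighting. The expected value of $r!\,P_G$ at the empirical distribution is $\lambda(G)\prod_{i<r}(1-i/m)$, and this is at most $\alpha$. So these Lagrangians tend to $\alpha$ from above. ∎

**Cuts.** A *cut* $X\mid Y$ of a set $W$ is an ordered bipartition of $W$. Its *bias* is $h=(|X|-|Y|)/2$. The pairs that it separates have total weight
$$|X||Y|=|W|^2/4-h^2.\tag{2}$$
To *flip* a set $S$ is to move each of its vertices to the other side. The new bias is $h_S=h-|S\cap X|+|S\cap Y|$. Applying Cauchy–Schwarz to $h\mp h_S$ gives, for $\omega,\omega'\ge0$,
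$$\omega h^2+\omega'h_S^2\ge\frac{\omega\omega'}{\omega+\omega'}\max\Big\{\big(|S\cap X|-|S\cap Y|\big)^2,\ \big(|X\setminus S|-|Y\setminus S|\big)^2\Big\},\tag{3}$$
where $0/0=0$.

Write $z_+=\max(z,0)$ and $\varphi(z)=(1-z)_+^2$. The following lemma shows that breaking a chain has a cost independent of the chain's length.

**Lemma 5.** *Let $0<\gamma\le1/2$ and $k\ge1$. If $z_0\ge\gamma$ and $z_1,\dots,z_k\ge0$, then*
$$\sum_{i<k}z_i\varphi(z_{i+1})\ge\gamma\varphi(z_k).$$

*Proof.* The case $k=1$ is clear. For $z,z'\ge0$ we have $\varphi(z)\ge1-2z$ and $\varphi(z')\le1$. Hence
$$\gamma\varphi(z)+z\varphi(z')\ge(\gamma\varphi(z)+z)\varphi(z')\ge\gamma\varphi(z'),$$
and induction completes the proof. ∎

## 3. Proof of Theorem 1

### The construction

Let
$$A=\{p,p',a_1,\dots,a_n\},\quad B=\{b,b'\},\quad C=\{q,q',c_1,\dots,c_n\},\quad D=\{d,d'\},$$
and put $U=A\cup B$ and $V=C\cup D$. Call a pair *crossing* if it lies in $A\times B$ or in $C\times D$.

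Each $e\in A\times B$ receives the cut of $V$ obtained from $C\mid D$ by flipping a set $S(e)$. Each $f\in C\times D$ receives the cut of $U$ obtained from $A\mid B$ by flipping a set $S(f)$. The nonempty flip sets are
$$\begin{aligned}
S(pb)&=\{q,q',d'\},& S(qd')&=\{p,p',b'\},\\
S(pb')&=\{c_n,d'\},& S(qd)&=\{a_1,b'\},\\
S(a_kb)&=\{c_k,d'\}\quad(1\le k\le n),\qquad& S(c_kd)&=\{a_{k+1},b'\}\quad(1\le k<n).
\end{aligned}$$

The 4-graph $G_n$ has the following edges:

- all sets $e\cup f$, for pairs $e\subseteq U$ and $f\subseteq V$, such that at least one of $e,f$ is crossing and the cut of each crossing one separates the other pair;
- the extra edge $\{p,p',q,q'\}$.

If $e$ and $f$ are both crossing, then at least one separates the other. Otherwise each of $e\cap S(f)$ and $f\cap S(e)$ would contain exactly one vertex. Both flip sets would then be nonempty, and the following checks rule this out.

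- The pair $e=pb$ meets $S(f)$ only for $f=qd'$, and then $f\subseteq S(e)$.
- The pair $e=pb'$ is contained in $S(qd')$. Every other listed $f$ is disjoint from $S(e)$.
- The pair $e=a_kb$ meets $S(f)$ only for $f=c_{k-1}d$, where $c_0=q$. This $f$ is disjoint from $S(e)$.

Thus the indicator that $e\cup f$ is an edge of the first kind equals
$$[e\text{ is crossing and separates }f]+[f\text{ is crossing and separates }e]-[\text{both are crossing}].$$

Let $\eta$ and $\zeta$ be the biases of $A\mid B$ and $C\mid D$. For a crossing pair $e$, let $h_e$ be the bias of its cut and $x_e$ the product of its two weights. Summing the indicator and using (2) gives
$$P_{G_n}=\frac{|U|^2|V|^2}{16}-\Delta+pp'qq',\qquad \Delta=\eta^2\zeta^2+\sum_{e\text{ crossing}}x_eh_e^2.\tag{4}$$

Give $p,p',q,q'$ weight $1/2$, give $b,d$ weight $n$, and give every other vertex weight 1. Then $|U|=|V|$ and every bias vanishes. After normalizing, (4) gives $\lambda(G_n)>3/32$.

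**Proposition 6.** *If some $a_k$ has weight zero, then $\Delta\ge pp'qq'$.*

Every subgraph on fewer than $n$ vertices misses some $a_k$. By Proposition 6 and (4), its Lagrangian is at most $3/32$. Theorem 1 then follows from Lemma 4 and (1).

### Proof of Proposition 6

We may assume that $g=pp'qq'>0$. Both sides are homogeneous of degree 2 in each of $U$ and $V$, so we may also assume $p+p'=q+q'=1$. Then $pp',qq'\le1/4$. We must show that $\Psi=\Delta/(4g)$ is at least $1/4$. Put
$$u=\min(b,1),\quad v=\min(d',1),\quad w=\min(b',1),\quad y=\min(d,1),$$
$$M=\max\{1-u,\ (w-a_1)_+\}.$$

Apply (3) to the following disjoint couples of terms of $\Delta$.

| Crossing pairs | Lower bound on their contribution to $\Psi$ |
|---|---|
| $pb,\ p'b$ | $u\varphi(v)$ |
| $qd',\ q'd'$ | $v\varphi(w)$ |
| $pb',\ p'b'$ | $w\varphi(y)$ |
| $qd,\ q'd$ | $yM^2$ |
| $a_kb,\ a_kb'$ | $2uw\,a_k(v-c_k)_+^2$ |
| $c_kd,\ c_kd'$ with $k<n$ | $2vy\,c_k(w-a_{k+1})_+^2$ |

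The third row uses the second term of the maximum in (3), and the fourth row uses both terms. The last two rows use $1/(4g)\ge4$, together with $bb'/(b+b')\ge uw/2$ and $dd'/(d+d')\ge vy/2$.

Since $|A|,|C|\ge1$, the term $\eta^2\zeta^2$ contributes at least $\varphi(u+w)\varphi(v+y)/4$. In particular,
$$\Psi\ge E+\tfrac14\varphi(u+w)\varphi(v+y),\qquad E=u\varphi(v)+v\varphi(w)+w\varphi(y)+y\varphi(u).$$
Call a number *large* if it is at least $9/20$, and *small* otherwise.

**Case 1: $u,v,w,y$ are all small.** Put $s=u+w$ and $t=v+y$, so that $s,t<1$. If $s+t\ge1$, then $E\ge(s+t)/4\ge1/4$.

Otherwise $st\le(s+t)/4$. The inequality $z^2\ge2z-1$ gives $E\ge s+t-2st$ and $\varphi(s)\varphi(t)\ge2(1-s)(1-t)-1$. Hence
$$\Psi\ge\tfrac14+\tfrac12(s+t-3st)\ge\tfrac14.$$

**Case 2: both large and small entries occur.** Consider the directed cycle $u\to v\to w\to y\to u$. There are at least three ordered pairs consisting of a large entry and a small entry, and at most two of them are arcs. So some directed path of length 2 or 3 runs from a large entry to a small one.

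Let $z$ be the penultimate entry of this path. Applying Lemma 5 to the part ending at $z$ gives
$$E\ge\tfrac9{20}(1-z)^2+\left(\tfrac{11}{20}\right)^2z\ge\left(\tfrac{11}{20}\right)^2-\tfrac59\left(\tfrac{11}{20}\right)^4>\tfrac14.$$

**Case 3: $u,v,w,y$ are all large.** Let $z_1,z_2,\dots$ be the sequence $a_1/w,\ c_1/v,\ a_2/w,\ c_2/v,\dots$, stopped at an $a_k$ of weight zero. Lemma 5 with $z_0=\gamma=1/2$ gives
$$\sum_{i\ge1}z_i\varphi(z_{i+1})\ge\tfrac12\big(1-\varphi(a_1/w)\big).$$
The last two rows of the table therefore contribute at least
$$2uyv^2w^2\sum_{i\ge1}z_i\varphi(z_{i+1})\ge uyv^2(w^2-M^2).$$
Add the first four rows, and use $M\ge1-u$ and $u,v,y\le1$. We obtain $\Psi\ge w(1-y)^2+yQ$, where
$$Q=(1-uv^2)(1-u)^2+u\big[(1-v)^2+v(1-w)^2+v^2w^2\big].$$

We claim that $Q\ge3/10$. First,
$$v(1-w)^2+v^2w^2\ge\frac{v^2}{1+v}\ge\frac{16v-4}{25},$$
where the second inequality is equivalent to $(3v-2)^2\ge0$. Next,
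$$(1-v)^2+\frac{16v-4}{25}-\frac13-\frac{v^2}{15}=\frac{70v^2-102v+38}{75}>0,$$
because the discriminant is negative. Thus
$$Q\ge(1-uv^2)(1-u)^2+\frac u3+\frac{uv^2}{15}.$$
The right side is affine in $v^2\in[0,1]$. At $v^2=0$ it equals $(1-u)^2+u/3\ge11/36$. At $v^2=1$ it equals $(1-u)^3+2u/5$. This is at least $3/10$, because $z^3+\frac1{20}+\frac1{20}\ge\frac25z$ for $z\ge0$ by AM–GM. The claim follows, and so
$$\Psi\ge\tfrac9{20}(1-y)^2+\tfrac3{10}y=\tfrac14+\tfrac9{20}\left(y-\tfrac23\right)^2\ge\tfrac14.\qquad∎$$

## 4. Proof of Theorem 2

We first show that $K_{13}$ contains an interval $[1,1+\delta]$. This time the cuts force the weights to halve along the chain, and the extra edges act as the digits of a real number. The use of overlapping tails to fill an interval also appears in [7].

### The construction

Take an infinite rooted path $s_0,s_1,\dots$, in which $s_{i+1}$ is a child of $s_i$. For each $i\ge10$, give $s_i$ sixteen further children, called the *leaves of rank $i$*. Write $v^-$ for the parent of a node $v$, and put $I=\{s_0,\dots,s_{10}\}$.

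Let $\Omega$ be a finite set of leaves, and let $T$ be the smallest subtree containing $I\cup\Omega$. Form four classes $A,B,C,D$ from the following vertices:

- $a_v\in A$, $b_v\in B$, $c_v\in C$ and $d_v\in D$ for each $v\in T$;
- $o_v\in A$ and $o'_v\in C$ for each $v\in T\setminus\{s_0\}$;
- one *spare* vertex in each class.

Put $U=A\cup B$, $V=C\cup D$ and $q_v=a_vb_vc_vd_v$. We define nine 4-graphs on $U\cup V$.

For $j=1,2,3$, the edges of $F_j$ are the sets $e\cup f$ such that $f\in C\times D$ and $e$ is a pair separated by the $j$th cut of $f$. This cut is $A\mid B$ unless $f=c_vd_v$ with $v\ne s_0$. In that case it is obtained from $A\mid B$ by flipping, for $j=1,2,3$ respectively,
$$\{o_v,a_v,b_{v^-}\},\qquad\{o_v,a_{v^-},b_v,b_{v^-}\},\qquad\{o_v,b_v\}.$$
If $\eta$ is the bias of $A\mid B$, these three cuts have biases
$$m_v-(a_v+b_v),\quad m_v-a_{v^-},\quad m_v-b_{v^-},\qquad\text{where } m_v=\eta-o_v+b_v+b_{v^-}.\tag{5}$$

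Define $F_4,F_5,F_6$ in the same way, exchanging $(A,B,a,b,o)$ with $(C,D,c,d,o')$. Put
$$\xi=\sum_{v\in I}(a_v+b_v),\qquad \xi'=\sum_{v\in I}(c_v+d_v),$$
and let $F_7=F_8=F_9$ be the complete 4-partite 4-graph with polynomial $\xi(|U|-\xi)\,\xi'(|V|-\xi')$.

Add vertices $u_1,\dots,u_9,y_1,\dots,y_8$, and write $Y=y_1\cdots y_8$ and $Z=u_1\cdots u_9$. Let $G_\Omega$ be the 13-graph with polynomial
$$P_{G_\Omega}=Y\sum_{j=1}^9u_jP_{F_j}+ZQ,\qquad Q=\sum_{v\in\Omega}q_v.$$

### A reduced problem

By homogeneity, when computing $\kappa(G_\Omega)$ we may assume that $|U|=|V|=2$ and $\sum u_j+\sum y_j=9$. Define
$$E(t_1,t_2,t_3)=\min_{m\in\mathbb R}\sum_{j=1}^3u_j(m-t_j)^2,$$
and define $E'$ in the same way using $u_4,u_5,u_6$. For $v\ne s_0$ put
$$R_v=c_vd_v\,E(a_v+b_v,a_{v^-},b_{v^-})+a_vb_v\,E'(c_v+d_v,c_{v^-},d_{v^-}).$$
Let $J=\xi(2-\xi)\xi'(2-\xi')$. Since $|A||B|\le1$ and $|C||D|\le1$, equations (2) and (5) give $P_{G_\Omega}\le\Phi_\Omega$, where
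$$\Phi_\Omega=Y\Big(\sum_{j=1}^6u_j+(u_7+u_8+u_9)J-\sum_vR_v\Big)+ZQ.$$

Let $k(\Omega)$ be the maximum of $\Phi_\Omega$ over nonnegative variables satisfying
$$\sum u_j+\sum y_j=9,\qquad\sum_v(a_v+b_v)\le2,\qquad\sum_v(c_v+d_v)\le2.$$
Here we allow finitely supported weights $(a_v,b_v,c_v,d_v)$ on the whole infinite tree. Setting those outside $T$ to zero does not decrease $\Phi_\Omega$, so the maximum exists. On this domain $J,Q\le1$. Also $Y\sum u_j\le1$ by AM–GM. It follows that $k(\emptyset)=1$. Clearly $k$ is monotone in $\Omega$.

Let $Q_v$ be the part of $Q$ contributed by the subtree rooted at $v$. Call $v$ *active* if $Q_v>0$.

**Lemma 7.** *Suppose $k(\Omega)>1$, and choose a maximizer with the fewest nodes carrying nonzero weight. Then:*

1. *Inactive nodes have zero weight, and $\xi,\xi'\in[0.99,1.01]$.*
2. *If $v\ne s_0$ is active, then $a_{v^-}$ and $b_{v^-}$ lie between $0.99(a_v+b_v)$ and $1.01(a_v+b_v)$. The same holds for $c,d$. In particular, $q_{v^-}\ge15q_v$.*
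3. *Every active leaf $v$ has $a_v=b_v$ and $c_v=d_v$.*

*Proof.* Put $u=\sum u_j$ and $\mu=\min u_j$. We have
$$1<\Phi_\Omega\le uY+Z,\qquad Y\le\Big(\frac{9-u}8\Big)^8\le e^{1-u},\qquad Z\le\Big(\frac u9\Big)^9.$$
If $2\le u\le7$, then $uY+Z\le2/e+(7/9)^9<1$. If $u\ge7$, then $uY\le9\cdot4^{-7}(9-u)/8\le1-u/9$ and $Z\le u/9$. Both are impossible, so $u<2$.

It follows that $Z\le4^{-8}\mu$ and $Y>1/4$. Also $\mu>0$, since $uY\le1$. Hence
$$Z\le\varepsilon\mu Y,\qquad\text{where }\varepsilon=4^{-7}<10^{-4}.$$
From $uY\le1<\Phi_\Omega$ we now obtain
$$\mu(1-J)+\sum_vR_v<\varepsilon\mu Q.\tag{6}$$
Thus $Q>0$ and $J>1-\varepsilon$, which gives the bounds on $\xi$ and $\xi'$. Every $v\in I$ has $Q_v=Q$ and so is active.

If $v\notin I$, setting its subtree to zero changes $\Phi_\Omega$ by at least $YR_v-ZQ_v$. By the choice of maximizer, inactive nodes have zero weight. This proves part 1. Together with (6), it also gives
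$$R_v\le\varepsilon\mu Q_v\qquad\text{for every }v\ne s_0.\tag{7}$$

We prove part 2 together with the bound $Q_v\le2q_v$, working upwards through the active nodes. This bound holds at leaves. Suppose that it holds at an active node $v\ne s_0$. Since $E(t_1,t_2,t_3)\ge\frac\mu2(t_i-t_j)^2$, inequality (7) gives
$$(a_{v^-}-a_v-b_v)^2\le4\varepsilon a_vb_v\le\varepsilon(a_v+b_v)^2.$$
The other three estimates are identical. Hence $q_{v^-}\ge0.99^4\cdot16q_v\ge15q_v$. Once all active children of an active path node $w$ have been treated, we have $Q_w\le(16+2)q_w/15\le2q_w$. This completes the induction.

Finally, an active leaf contributes $Zq_v-YR_v$ to $\Phi_\Omega$, and this is positive by minimality. With $a_v+b_v$ fixed, this contribution is an affine function of $a_vb_v$ with nonpositive constant term. Its slope is therefore positive, which forces $a_v=b_v$. Likewise $c_v=d_v$. ∎

**Lemma 8.** $\kappa(G_\Omega)=k(\Omega)$.

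*Proof.* We know that $1\le\kappa(G_\Omega)\le k(\Omega)$, so assume $k(\Omega)>1$. Take the maximizer from Lemma 7, and put $\sigma_v=a_v+b_v$.

For $v\ne s_0$ we have $\sigma_v\le\sigma_{v^-}/1.98$. Together with $0.99\le\xi\le1.01$, this gives
$$\sigma_{s_0}\ge0.49,\qquad\sum_{v\notin I}\sigma_v\le17\cdot1.01\sum_{j\ge11}1.98^{-j}<0.02,\qquad\sum_v\sigma_v\le1.03.\tag{8}$$
Every active node is a leaf or has an active child. So Lemma 7 gives $a_v,b_v\in[0.49\sigma_v,0.51\sigma_v]$.

For active $v\ne s_0$, let $m_v$ attain the minimum defining $E(\sigma_v,a_{v^-},b_{v^-})$, and set $o_v=b_v+b_{v^-}-m_v$. As $m_v$ is a weighted mean of the three arguments, we have $0\le o_v\le0.53\sigma_v$. For inactive $v$, set $o_v=0$.

The weight now assigned to either $A$ or $B$ is at most $0.51\cdot1.03+0.53\cdot0.54<1$. Use the spare vertices to make $|A|=|B|=1$, and treat $C,D$ in the same way. All unflipped cuts then have bias zero. By (5), $P_{G_\Omega}=\Phi_\Omega$. ∎

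### Filling an interval

The function $k$ has three further properties.

**(a)** *If $\ell$ has rank 10, then $k(\{\ell\})>1$.*

On the path from $s_0$ to $\ell$, take $a_v=b_v=c_v=d_v$, halving at each step and scaled so that $\xi=\xi'=1$. Give all other nodes weight zero, and take $u_j=1/9$ and $y_j=1$. Then $\Phi_{\{\ell\}}=1+9^{-9}q_\ell$.

**(b)** *If $\ell$ has rank $i$, then $k(\Omega\cup\{\ell\})\le k(\Omega)+15^{-i}$.*

We may assume that the left side exceeds 1. At the maximizer from Lemma 7, we have $Zq_\ell\le15^{-i}q_{s_0}\le15^{-i}$.

**(c)** *Suppose that $\ell\notin\Omega$ has rank $i$ and that all leaves in $\Omega$ have rank at most $i$. Let $\Lambda$ be the set of sixteen leaves of rank $i+1$. Then $k(\Omega\cup\{\ell\})\le k(\Omega\cup\Lambda)$.*

Again assume that the left side exceeds 1, and take the maximizer from Lemma 7. We may assume that $\ell$ is active. The subtree at $s_{i+1}$ has zero weight. Move the four weights of $\ell$ to its sibling $s_{i+1}$, and give each leaf in $\Lambda$ half of those four weights.

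By part 3 of Lemma 7, each new leaf has $R_v=0$, so $\sum R_v$ is unchanged. The new leaves contribute $16\cdot q_\ell/16=q_\ell$ to $Q$. The new weights are feasible by (8). This proves (c).

Now list the leaves as $\ell_1,\ell_2,\dots$ in order of rank, and put $1+\delta=k(\{\ell_1\})$. By (a), $\delta>0$. Fix $\theta\in[1,1+\delta)$. Starting from $\Omega=\emptyset$, consider the leaves in turn, and add a leaf exactly when doing so keeps $k(\Omega)\le\theta$.

The first leaf is rejected. There is no last rejected leaf: if there were, all leaves of the next rank would be accepted, contradicting (c). So leaves of arbitrarily large rank are rejected, and (b) shows that $k(\Omega)\to\theta$. By Lemma 8 and the closedness of $K_{13}$,
$$[1,1+\delta]\subseteq K_{13}.$$
With (1), this proves the first assertion of Theorem 2. It also gives $[1,(1+\delta)^{\lfloor r/13\rfloor}]\subseteq K_r$. Hence, for all sufficiently large $r$,
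$$[\rho_r,5\rho_r]\subseteq\Pi_r.\tag{9}$$

### Extending the interval to 1

Given an $r$-graph $G$ and an $(r-1)$-graph $H$, form an $r$-graph on $(V(G)\times V(H))\cup\{*\}$ with two kinds of edges:

- the $r$-sets whose first coordinates form an edge of $G$;
- the sets consisting of $*$ and an $(r-1)$-set whose second coordinates form an edge of $H$.

Its Lagrangian is $\Gamma(\lambda(G),\lambda(H))$, where
$$\Gamma(\theta,\theta')=\max_{0\le z\le1}\big(\theta z^r+r\theta'(1-z)z^{r-1}\big).$$
The upper bound follows by taking marginals, and a product weighting attains it. By continuity, $\Gamma$ maps $\Pi_r\times\Pi_{r-1}$ into $\Pi_r$.

Let $t$ be maximal with $[\rho_r,t]\subseteq\Pi_r$. By (9), $t\ge5\rho_r$. Suppose that $t<1$. Adding one edge to an $(r-1)$-graph raises its Lagrangian by at most $\rho_{r-1}<3\rho_r$. Building a large complete $(r-1)$-graph edge by edge therefore gives some $\theta'\in\Pi_{r-1}$ with $t<\theta'\le t+3\rho_r$.

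Since $r(1-z)z^{r-1}\le1/2$, we have
$$\Gamma(\rho_r,\theta')\le\rho_r+\theta'/2\le t.$$
On the other hand, $\Gamma(t,\theta')>t$, because the function being maximized has value $t$ and negative derivative at $z=1$. By the intermediate value theorem, $\Pi_r$ contains $[t,\Gamma(t,\theta')]$. This contradicts the maximality of $t$.

Thus $t=1$. Since $0\in\Pi_r$ and $\Pi_r\cap(0,\rho_r)=\emptyset$, Theorem 2 follows. ∎

## 5. Proof of Theorem 3

### The construction

Let $V=V_0\cup V_1\cup V_2\cup V_3$, where
$$V_0=\{e,t\},\quad V_1=\{e'\},\quad V_2=\{c_k:k\in\mathbb Z_n\},\quad V_3=\{d_1,\dots,d_n\}.$$
Let $U=A\cup B$, where $A=\{p_1,p_2,p_3,a\}$ and $B=\{b_v:v\in V\setminus V_0\}$. Each vertex of $V$ receives a cut of $U$, and each vertex of $U$ receives a cut of $V$:

- The vertices of $V_0$ receive $A\mid B$.
- Each $v\in V\setminus V_0$ receives $A\mid B$ with $\{p_1,p_2,p_3,b_v\}$ flipped.
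- The vertex $p_i$ receives the cut separating $V_0\cup V_i$ from the rest of $V$.
- The vertices $a$ and $b_{e'}$ receive the *base cut* $V_2\cup V_3\mid V_0\cup V_1$.
- The vertex $b_{c_k}$ receives the base cut with $\{t,c_{k+1}\}$ flipped.
- The vertex $b_{d_j}$ receives the base cut with $\{t,d_j\}$ flipped.

The 3-graph $H_n$ consists of the extra edge $\{p_1,p_2,p_3\}$ and all triples formed by a vertex and a pair separated by its cut.

Put $N=|U|$ and $M=|V|$. For a vertex $w$, let $h_w$ be the bias of its cut. By (2),
$$P_{H_n}=\frac{(N+M)^3}{16}-\Delta+p_1p_2p_3,\qquad\Delta=\frac{(N+M)(N-M)^2}{16}+\sum_{w\in U\cup V}w\,h_w^2.$$

Take $p_i=1/3$, $a=2n$, $e=n-1$ and $e'=n$, and give every other vertex weight 1. Every bias vanishes. Rescaling $U$ and $V$ to have weight $1/2$ each shows that $\lambda(H_n)>3/8$.

By Lemma 4, it remains to prove that $\Delta\ge p_1p_2p_3$ whenever some $c_k$ has weight zero.

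### The estimate

Suppose instead that $\Delta<g=p_1p_2p_3$. Scale so that $p_1+p_2+p_3=1$. Write $\sum_ip_ih_{p_i}^2=\theta^2g$ with $0\le\theta<1$, and let $L$ be the sum of the other terms of $\Delta$. Then
$$L<(1-\theta^2)/27.$$

Put $m_i=|V_i|$ and $m=\min_im_i$. Each $m_i$ has the form $M/4+(\pm h_{p_1}\pm h_{p_2}\pm h_{p_3})/2$. By Cauchy–Schwarz, the square of this signed sum is at most $\theta^2g\sum_i1/p_i\le\theta^2/3$. Therefore
$$m\ge M/4-0.29\,\theta.\tag{10}$$

**Step 1: $M>7/5$.** We have $N\ge1$. If $M\le1/3$, the first term of $\Delta$ is already at least $1/27$, which is impossible.

Every cut of $U$ has $p_1,p_2,p_3$ on the same side, so $h_v^2\ge(1-N/2)_+^2$ for all $v\in V$. If $1/3\le M\le7/5$, it follows that
$$L\ge\frac M4(2-N)_+^2+\frac M8(N-M)_+^2\ge\frac{M(2-M)^2}{12}>\frac1{27},$$
which is also impossible.

**Step 2: all four parts are heavy.** By (10), $m\ge0.35-0.29\,\theta\ge(1-\theta^2)/4$. Define nonnegative numbers $\epsilon_i$ and $\epsilon$ by
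$$\epsilon_i^2=\frac1{m_i}\sum_{v\in V_i}v\,h_v^2,\qquad\epsilon^2=\sum_{i=0}^3\epsilon_i^2.$$
Then $\epsilon^2\le L/m<4/27$.

Let $\eta$ be the bias of $A\mid B$, so that $\eta^2=\epsilon_0^2$, and put $\sigma=1-\eta$. For $v\in V\setminus V_0$ we have $h_v=b_v-\sigma$. Thus for each $i\ge1$, some $v\in V_i$ has $b_v\ge\sigma-\epsilon_i$. Writing $\beta_i=\sum_{v\in V_i}b_v$, we obtain
$$N/2=\eta+\beta_1+\beta_2+\beta_3\ge3-2\eta-\epsilon_1-\epsilon_2-\epsilon_3\ge3-\sqrt7\,\epsilon.$$
Hence $N>3.96$. The inequality $(N+M)(N-M)^2<16/27$ now gives $M>N-0.3$. By (10),
$$m>N/4-0.365>5/8.$$
Consequently $\epsilon<(27m)^{-1/2}<1/4$ and $\sigma>3/4$. Moreover,
$$\beta_3=N/2-\eta-\beta_1-\beta_2\le N/2-2+\sqrt3\,\epsilon<2m-0.8.\tag{11}$$

**Step 3: the broken chain.** Let $\tau$ be the weight of $t$ plus the bias of the base cut. The cuts of $b_{c_k}$ and $b_{d_j}$ have biases $\tau-c_{k+1}$ and $\tau-d_j$, respectively. We claim that $\tau<1/3$.

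Suppose not. Choose $k$ with $b_{c_k}\ge\sigma-\epsilon_2\ge\sigma/2$. Let $z_0,z_1,\dots$ be the sequence
$$b_{c_k}/\sigma,\quad3c_{k+1},\quad b_{c_{k+1}}/\sigma,\quad3c_{k+2},\quad\dots,$$
stopped at the first $c_j$ of weight zero. The vertex corresponding to a nonfinal entry $z_i$ contributes at least
$$\min\{\sigma/9,\ \sigma^2/3\}\,z_i\varphi(z_{i+1})\ge\tfrac1{12}z_i\varphi(z_{i+1})$$
to $L$. Lemma 5 then gives $L\ge1/24$, a contradiction.

**Step 4: conclusion.** Put $S=\sum_jd_jb_{d_j}$. Cauchy–Schwarz, applied to the terms of $L$ coming from $V_3$, gives
$$S\ge m_3(\sigma-\epsilon_3)\ge m(1-\sqrt2\,\epsilon)\ge m-\sqrt{2m/27}.$$
Applying it instead to $\sum_jb_{d_j}(d_j-\tau)^2\le L$, and using (11) and Step 3, gives
$$S\le\tau\beta_3+\sqrt{\beta_3L}\le\frac{2m-0.8}3+\sqrt{2m/27}.$$
Together these imply $(m+0.8)/3\le2\sqrt{2m/27}$. But AM–GM gives $(m+0.8)/3\ge2\sqrt{0.8m/9}$, and $0.8/9>2/27$. This contradiction proves Theorem 3. ∎
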